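\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\vp}{\varepsilon}
\newcommand{\Hs}{\mathcal H}
\newcommand{\BB}{\mathbb B}
\newcommand{\KK}{\mathbb K}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\cb}{\mathrm{cb}}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{example}[lem]{Example}

\title{Near inclusions characterise type $\mathrm{I}$ C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A\subseteq_\gamma B$ be a near inclusion of C$^*$-algebras with $B$ of type I. We show that $A$ is type I if $\gamma<1$, and that $A$ embeds into $B$ if $\gamma<1/2$ and $A$ is separable. Both constants are optimal. Conversely, every separable C$^*$-algebra which is not type I admits arbitrarily small near inclusions from algebras that do not embed into it. We also obtain arbitrarily close separable C$^*$-algebras which are not isomorphic.
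\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the passage from a near inclusion of C$^*$-algebras to a genuine one. For C$^*$-algebras $A$ and $B$ on a Hilbert space, the notation $A\subseteq_\gamma B$ means that each contraction in $A$ is within $\gamma$ of an element of $B$. One would like to know which properties of $B$ are then inherited by $A$, and whether $A$ is isomorphic to a subalgebra of $B$. We find the exact values of $\gamma$ which guarantee that the type I property is inherited, and that a separable algebra embeds, when $B$ is type I. We also prove that no other separable algebra $B$ has an embedding theorem of this kind.

Perturbation theory for operator algebras began with the work of Kadison and Kastler \cite{KK}. Phillips \cite{Ph} showed that algebras close to separable type I algebras are type I. The one-sided theory is due to Christensen \cite{Ch3}, who obtained embeddings from small near inclusions of von Neumann algebras when the smaller algebra is injective, and also when the larger is injective and the smaller has Kadison's similarity property. For C$^*$-algebras, Christensen, Sinclair, Smith, White and Winter \cite[Corollary 4.4]{CSSWW} embedded $A$ into $B$ when both are nuclear, $A$ is separable and $\gamma<1/420000$. Hirshberg, Kirchberg and White \cite{HKW} removed the hypothesis on $B$, at the cost of a smaller constant. This gives a C$^*$-algebraic form of Christensen's first result.

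Our starting point is the paper \cite{CSSW} of Christensen, Sinclair, Smith and White, which asks for a C$^*$-algebraic form of the second result. Its main theorem states that if $B$ is separable and type I, $A$ has the distance property $D_k$ (a quantitative form of the similarity property), and
\[
A\subseteq_\gamma B,\qquad (16k^2+52k+40)\gamma<1/201,
\]
then $A$ is type I. An embedding follows when also $\gamma<1/420000$. As explained in \cite{CSSW}, a positive solution of the similarity problem allows one value of $k$ to be used for all $A$, and such a solution has been given in the recent preprint \cite{OA1}. Together these remove the hypothesis on $A$, for separable $B$ and $\gamma$ below a small universal constant. We do not use \cite{OA1}.

The authors of \cite{CSSW} also record that no small near inclusion of separable C$^*$-algebras was known to lack an embedding, and that no close separable C$^*$-algebras were known to be nonisomorphic. The examples of Choi and Christensen \cite{CC} are nonseparable. The preprint \cite{OA2} constructs close separable algebras which are not unitarily conjugate, but expressly makes no claim about abstract isomorphism.

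Our results are as follows.
\begin{enumerate}
\item If $B$ is type I and $A\subseteq_\gamma B$ with $\gamma<1$, then $A$ is type I (Theorem \ref{thm:typeI}). No separability or similarity hypothesis is needed.
\item If moreover $\gamma<1/2$ and $A$ is separable, as is automatic for separable $B$, then $A$ embeds into $B$ (Corollary \ref{cor:embed}). The same holds whenever $A$ is separable and both algebras are nuclear (Theorem \ref{thm:embed}).
\item If $B$ is separable and not type I, then for every $\gamma>0$ there is a separable non-exact algebra $A\subseteq_\gamma B$ which does not embed into $B$ (Theorem \ref{thm:converse}). In particular, the C$^*$-algebraic form of Christensen's second result is false.
\item There are arbitrarily close separable C$^*$-algebras of which one is exact and the other is not (Theorem \ref{thm:close}). So the separable Kadison--Kastler conjecture fails even for abstract isomorphism.
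\end{enumerate}
The examples in Section \ref{sec:near} show that (1) fails at $\gamma=1$, and that (2) fails both at $\gamma=1/2$ and without separability.

We prove (1) without composition series, by testing the near inclusion against a random unitary in a large matrix algebra. For (2) we follow Christensen's method \cite{Ch1} of moving a Stinespring projection into a commutant. The optimal constant comes from handling degenerate representations without loss, and from using a homotopy of projections in place of a norm estimate in the intertwining argument. For (3) and (4) we twist the Pytlik--Szwarc deformation \cite{PS} of the regular representation of a free group by the matrix models of Haagerup and Thorbj{\o}rnsen \cite{HT}. This deformation, combined with Fell's absorption principle, is also the source of the examples in \cite{OA2}. The matrix models are what turn the obstruction into an isomorphism invariant.

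\section{Near inclusions}\label{sec:near}

This section fixes notation and gives the examples which mark the limits of our positive results. Ideals are closed, $\otimes$ is the minimal tensor product, and an embedding is an injective $*$-homomorphism, not necessarily unital. We abbreviate `completely positive contraction' to cpc map. We write $\widetilde D$ for $D$ with a new unit adjoined and $D_\infty$ for $\ell^\infty(D)/c_0(D)$, which contains $D$ as the constant sequences.

\begin{definition}
Let $A,B\subseteq\BB(\Hs)$ be C$^*$-algebras and let $\gamma>0$. We write $A\subseteq_\gamma B$ if every $a\in A$ satisfies $\|a-b\|\le\gamma\|a\|$ for some $b\in B$. We write $A\subseteq_{\cb,\gamma}B$ if $M_r(A)\subseteq_\gamma M_r(B)$ for all $r\ge1$.
\end{definition}

If $A\subseteq_\gamma B$ and $B\subseteq_\gamma A$, then the Kadison--Kastler distance between $A$ and $B$, which is the Hausdorff distance between their unit balls, is at most $2\gamma$. The following observation is well known (compare \cite[Proposition 2.10]{CSSWW}).

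\begin{lem}\label{lem:sep}
If $A\subseteq_\gamma B$ with $\gamma<1/2$ and $B$ is separable, then $A$ is separable.
\end{lem}

\begin{proof}
Choose $c$ with $2\gamma<c<1$. If $A$ is nonseparable, Riesz's lemma and transfinite induction give uncountably many unit vectors in $A$ at mutual distances at least $c$. Their approximants in $B$ are at mutual distances at least $c-2\gamma$, which is impossible.
\end{proof}

\begin{example}\label{ex:constants}
The relation $A\subseteq_1B$ holds for all $A$ and $B$, so nothing can be inherited at $\gamma=1$. Now let $B=C_0(0,1]$ act by multiplication on $\ell^2(\mathbb Q\cap(0,1])$, and let $p$ be the projection onto the basis vector at the point $1$. The function $b(s)=s/2$ satisfies $\|p-b\|=1/2$, so $\CC p\subseteq_{1/2}B$. Since $B$ has no nonzero projections, $\CC p$ does not embed into $B$.
\end{example}

The next example uses algebras of the kind introduced by Akemann and Doner \cite{AD}, and is in the spirit of \cite{CC}.

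\begin{example}\label{ex:nonsep}
For each $\gamma>0$ there are nonseparable type I algebras $A\subseteq_\gamma B$ such that $A$ does not embed into $B$.

Fix distinct rank one projections $e_0,e_1\in M_2$ with $\|e_0-e_1\|<\gamma$. Fix also a family $(S_\alpha)_{\alpha\in\mathbb R}$ of infinite subsets of $\NN$ with pairwise finite intersections. For a function $\kappa\colon\mathbb R\to\{0,1\}$, let $A_\kappa\subseteq\ell^\infty(M_2)$ be generated by $c_0(M_2)$ and the projections $P_\alpha=1_{S_\alpha}e_{\kappa(\alpha)}$. The quotient $A_\kappa/c_0(M_2)$ is abelian, so $A_\kappa$ is type I. Let $B$ be the algebra corresponding to $\kappa=0$.

The finite sums $a=k+\sum c_\alpha P_\alpha$ with $k\in c_0(M_2)$ are dense in $A_\kappa$, and satisfy $|c_\alpha|\le\|a\|$. Working modulo $c_0(M_2)$ gives $d(a,B)\le\|e_0-e_1\|\,\|a\|$. Thus $A_\kappa\subseteq_\gamma B$.

Suppose that $\theta\colon A_\kappa\to B$ is an embedding. The $n$th copy of $M_2$ is an ideal of $A_\kappa$, and $\theta$ maps it isomorphically onto some coordinate $m(n)$. Hence there are unitaries $u_n\in M_2$ with $\theta(a)_{m(n)}=u_na_nu_n^*$ for all $a\in A_\kappa$, and $n\mapsto m(n)$ is injective. Every $b\in B$ satisfies $d(b_m,\CC e_0)\to0$. Taking $b=\theta(P_\alpha)$, we find that $u_n^*e_0u_n\to e_{\kappa(\alpha)}$ as $n\to\infty$ in $S_\alpha$. So the sequence $(u_n)$ determines $\kappa$. There are only $2^{\aleph_0}$ such sequences, and there are $2^{2^{\aleph_0}}$ functions $\kappa$. Therefore some $A_\kappa$ does not embed into $B$.
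\end{example}

\section{Type $\mathrm{I}$ C$^*$-algebras}\label{sec:typeI}

Our aim here is to show that the type I property passes through every near inclusion with $\gamma<1$. We use two standard facts, neither of which needs separability. First, if $B$ is type I, then $B$ is nuclear and $B^{**}$ is a type I von Neumann algebra. Second, by the theorem of Glimm and Sakai, a C$^*$-algebra which is not type I has a C$^*$-subalgebra admitting a surjection onto the CAR algebra $M_{2^\infty}$. See \cite{Gl}, \cite[Section 4.6]{Sa} and \cite[Chapter IV]{Bl}.

Let $R\supseteq M_{2^\infty}$ be the hyperfinite II$_1$ factor with trace $\tau$, and write $\|y\|_p=\tau(|y|^p)^{1/p}$. For $n$ a power of $2$, let $M_n\subseteq M_{2^\infty}$ be the standard unital subalgebra. Let $du$ be Haar probability measure on its unitary group $U(n)$. The first lemma treats an abelian algebra. It is a version of the data hiding phenomenon in quantum information theory, for which see \cite{MWW}.

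\begin{lem}\label{lem:abelian}
Let $M$ be a von Neumann algebra with centre $Z$, let $\Phi\colon M\to R$ be a cpc map and let $v\in M$ be a contraction. Put
\[
F(u)=\sup\{|\tau(u^*\Phi(zv))|:z\in Z,\ \|z\|\le1\},\qquad u\in U(n).
\]
Then $\int_{U(n)}F(u)\,du\le n^{-1/2}$.
\end{lem}

\begin{proof}
Composing $\Phi$ with the trace preserving expectation onto $M_n$ does not change $F$, so we may assume that $\Phi(M)\subseteq M_n$. For $y\in M_n$, the Schur orthogonality relations give $\int|\tau(u^*y)|^2\,du=n^{-2}\|y\|_2^2$. Also $\|y\|_2\le n^{1/2}\|y\|_1$. Hence
\begin{equation}\label{eq:haar}
\int_{U(n)}|\tau(u^*y)|\,du\le n^{-1/2}\|y\|_1 .
\end{equation}
If $z\in Z$ is a projection, then $\left(\begin{smallmatrix}z&zv\\ zv^*&z\end{smallmatrix}\right)\ge0$. Apply $\Phi$ entrywise, compress by the column $(w,-1)^T$ with $w\in U(n)$, and take the trace. This gives $\operatorname{Re}\tau(w^*\Phi(zv))\le\tau(\Phi(z))$, so
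\begin{equation}\label{eq:L1}
\|\Phi(zv)\|_1\le\tau(\Phi(z)).
\end{equation}

For a finite partition $\mathcal P$ of the identity into central projections, put $F_{\mathcal P}(u)=\sum_{z\in\mathcal P}|\tau(u^*\Phi(zv))|$. By \eqref{eq:haar} and \eqref{eq:L1}, $\int F_{\mathcal P}\,du\le n^{-1/2}$. Elements with finite spectrum are dense in the unit ball of $Z$, so the continuous functions $F_{\mathcal P}$ increase under refinement to the continuous function $F$. The convergence is uniform by Dini's theorem, and the result follows.
\end{proof}

\begin{lem}\label{lem:random}
Let $B$ be a type $\mathrm I$ C$^*$-algebra, let $\Phi\colon B\to R$ be a cpc map and let $\vp>0$. Then there is a unitary $u\in M_{2^\infty}$ such that
\[
|\tau(u^*\Phi(b))|\le3\vp\|b\|,\qquad b\in B.
\]
\end{lem}

\begin{proof}
Extend $\Phi$ to a normal cpc map on $M=B^{**}$ and put $\omega=\tau\circ\Phi$. The identity of $M$ is a sum of orthogonal abelian projections. We can therefore choose finitely many of them, $p_1,\dots,p_k$, whose sum $p$ satisfies $\omega(1-p)\le\vp^2$. For $y\in M$ and a unitary $u\in R$, the Schwarz inequality gives
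\[
|\tau(u^*\Phi(y))|^2\le\|\Phi(y)\|_2^2\le\min\{\omega(y^*y),\omega(yy^*)\}.
\]
Let $x\in M$ be a contraction. Since $x-pxp=x(1-p)+(1-p)xp$, we obtain
\begin{equation}\label{eq:cut}
|\tau(u^*\Phi(x-pxp))|\le2\vp .
\end{equation}

Let $c_{ij}$ be the product of the central supports of $p_i$ and $p_j$. Abelian projections with the same central support are equivalent, so there is $v_{ij}\in M$ with $v_{ij}v_{ij}^*=c_{ij}p_i$ and $v_{ij}^*v_{ij}=c_{ij}p_j$. The contraction $v_{ij}^*p_ixp_j$ lies in $p_jMp_j=Zp_j$, where $Z$ is the centre of $M$. It therefore equals $z_{ij}p_j$ for a contraction $z_{ij}\in Z$, and then $p_ixp_j=z_{ij}v_{ij}$.

Let $F_{ij}$ be the function of Lemma \ref{lem:abelian} for $v=v_{ij}$. By \eqref{eq:cut},
\[
\sup_{\|x\|\le1}|\tau(u^*\Phi(x))|\le2\vp+\sum_{i,j=1}^kF_{ij}(u),\qquad u\in U(n).
\]
The right hand side has integral at most $2\vp+k^2n^{-1/2}$. As $k$ does not depend on $n$, this is less than $3\vp$ for large $n$.
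\end{proof}

The first of our main results is now within reach.

\begin{thm}\label{thm:typeI}
Let $A,B\subseteq\BB(\Hs)$ be C$^*$-algebras with $A\subseteq_\gamma B$ for some $\gamma<1$. If $B$ is type $\mathrm I$, then so is $A$.
\end{thm}

\begin{proof}
Suppose not. Then there are a C$^*$-subalgebra $A_0\subseteq A$ and a surjective $*$-homomorphism $A_0\to M_{2^\infty}\subseteq R$. Since $R$ is injective, this extends to a cpc map $\Phi\colon\BB(\Hs)\to R$. Given $\vp>0$, apply Lemma \ref{lem:random} to $\Phi|_B$ to obtain a unitary $u\in M_{2^\infty}$. Lift $u$ to a contraction $a\in A_0$, and choose $b\in B$ with $\|a-b\|\le\gamma$. Then
\[
1=\tau(u^*\Phi(a))\le\|a-b\|+|\tau(u^*\Phi(b))|\le\gamma+3\vp(1+\gamma).
\]
This is a contradiction for small $\vp$.
\end{proof}

\section{Embeddings}\label{sec:embed}

In this section we obtain embeddings for all $\gamma<1/2$. Recall that the weak closure of a nuclear C$^*$-algebra in any representation is injective. Recall also that an injective von Neumann algebra $M\subseteq\BB(\Hs)$ has Schwartz's property P: for every $T\in\BB(\Hs)$, the weakly closed convex hull of $\{u^*Tu:u\in M\text{ unitary}\}$ meets $M'$. See \cite{Co} and \cite[Chapter IV]{Bl}.

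The first lemma rests on Christensen's distance estimate for algebras with property P \cite{Ch2}. The passage to degenerate representations in \cite[Lemma 2.4]{CSSW} would double the constant. We avoid this by using the self-adjoint matrix completion of Krein and Parrott \cite{Pa}.

\begin{lem}\label{lem:distance}
Let $A$ be a separable nuclear C$^*$-algebra and let $\pi\colon A\to L$ be a $*$-homomorphism into a unital C$^*$-algebra. Let $\delta>0$, and suppose that $T\in L_\infty$ is self-adjoint and satisfies $\|[T,\pi(a)]\|\le\delta\|a\|$ for $a\in A$. Then there is a self-adjoint $x\in\pi(A)'\cap L_\infty$ with $\|x-T\|\le\delta$.
\end{lem}

\begin{proof}
By scaling, assume that $\delta=1$. Let $M$ be the weak$^*$ closure of $\pi(A)$ in $W=(L_\infty)^{**}$, and let $e$ be the unit of $M$. By Kaplansky's density theorem, $\|[T,y]\|\le\|y\|$ for $y\in M$. Property P, applied to $eTe$, gives a self-adjoint $h\in eWe\cap M'$ in the weak$^*$ closed convex hull of the elements $u^*Tu$, with $u$ unitary in $M$. Since $Te-u^*Tu=[T,u^*]u$, we have $\|(T-h)e\|\le1$.

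Put $c=e(T-h)e$ and $s=(e-c^2)^{1/2}$. The last inequality shows that $(1-e)(T-h)e=ys$ for some contraction $y\in(1-e)We$. Define
\[
k=\begin{pmatrix}e&y\end{pmatrix}\begin{pmatrix}c&s\\ s&-c\end{pmatrix}\begin{pmatrix}e\\ y^*\end{pmatrix}\in W.
\]
Each of the three factors is a contraction, so $k$ is a self-adjoint contraction. Moreover $ke=c+ys=(T-h)e$. Thus $(T-k)e=h=e(T-k)$, and so $T-k$ commutes with $M$.

Choose a net of self-adjoint contractions $k_\iota\in L_\infty$ converging weak$^*$ to $k$. Then $[T-k_\iota,\pi(a)]\to0$ weakly in $L_\infty$ for each $a\in A$. Let $(a_i)$ be dense in $A$. Taking convex combinations, we find for each $j$ a self-adjoint contraction $k^{(j)}\in L_\infty$ with $\|[T-k^{(j)},\pi(a_i)]\|<1/j$ for $i\le j$. Represent $k^{(j)}$ by self-adjoint contractions $(k^{(j)}_n)_n$. If $j(n)\to\infty$ slowly enough, then $x=T-(k_n^{(j(n))})_n$ commutes with every $\pi(a_i)$.
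\end{proof}

Let $\chi$ be the characteristic function of $(1/2,\infty)$. The bound $1/\sqrt2$ in the next lemma is a case of the $\sin2\theta$ theorem of Davis and Kahan \cite{DK}.

\begin{lem}\label{lem:angle}
Let $p$ be a projection and $x$ a self-adjoint element of a unital C$^*$-algebra $D$, with $\|x-p\|<1/2$. Then $1/2$ is not in the spectrum of $x$, and
\[
\|\chi(x)-p\|\le2\|x-p\|,\qquad\|\chi(x)-p\|<1/\sqrt2 .
\]
\end{lem}

\begin{proof}
The spectrum of $x$ lies within $\|x-p\|$ of $\{0,1\}$, which gives the first two assertions. Put $f=\chi(x)$, $X=2x-1$ and $P=2p-1$. Then $\|PX-1\|<1$, so $PX+XP$ is positive and invertible.

Suppose that $\mu$ is in the spectrum of $fPf$ in $fDf$. Choose a state $\varphi$ with $\varphi(f)=1$ and $\varphi((fPf-\mu f)^2)=0$. As $f$ commutes with $X$, we get $0<\varphi(PX+XP)=2\mu\varphi(X)$. Since $\varphi(X)>0$, it follows that $\mu>0$. Hence $\|f(1-p)f\|<1/2$. The same argument for $1-x$ and $1-p$ gives $\|(1-f)p(1-f)\|<1/2$. Finally, $\|f-p\|=\max\{\|f(1-p)\|,\|(1-f)p\|\}$.
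\end{proof}

The next theorem improves \cite[Corollary 4.4]{CSSWW}, where $\gamma<1/420000$ and the error is $28\gamma^{1/2}$. The last two steps of the proof are an intertwining by reparametrisation, as in \cite[Section 4]{Ga}.

\begin{thm}\label{thm:embed}
Let $A,B\subseteq\BB(\Hs)$ be nuclear C$^*$-algebras, with $A$ separable, and suppose that $A\subseteq_\gamma B$ for some $\gamma<1/2$. For each finite subset $X$ of the unit ball of $A$, there is an embedding $\theta\colon A\to B$ with $\|\theta(a)-a\|\le8\gamma$ for $a\in X$.
\end{thm}

\begin{proof}
Fix $\delta$ with $\gamma<\delta<1/2$ and $(2+4\sqrt2)\delta<8\gamma$. Choose a separable C$^*$-subalgebra $B_0\subseteq B$ with $A\subseteq_\delta B_0$, and put $C=C^*(A,B)$. By nuclearity of $B$ and Arveson's extension theorem, there are cpc maps $\phi_n\colon C\to B$ with $\phi_n(b)\to b$ for $b\in B_0$. Then
\begin{equation}\label{eq:phi}
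\limsup_n\|\phi_n(a)-a\|\le2\delta\|a\|,\qquad a\in A.
\end{equation}

Extend $\phi_n$ to a unital completely positive map $\widetilde C\to\widetilde B$, and take its minimal Stinespring dilation \cite[Chapter 5]{La}. This consists of a Hilbert $\widetilde B$-module $E_n$, a unital representation $\pi_n$ of $\widetilde C$ by adjointable operators, and a vector $\xi_n\in E_n$ such that $\phi_n(c)=\langle\xi_n,\pi_n(c)\xi_n\rangle$ and $\pi_n(\widetilde C)\xi_n\widetilde B$ has dense span. Put $E=\bigoplus_nE_n$ and $\pi=\bigoplus_n\pi_n$, and let $L$ be the C$^*$-algebra of adjointable operators on $E$. Then $\langle\xi_m,\xi_n\rangle=0$ for $m\ne n$ and $\langle\xi_n,\xi_n\rangle=1$. By minimality,
\begin{equation}\label{eq:inB}
\langle\zeta,\pi(c)\zeta'\rangle\in B,\qquad c\in C,\quad\zeta,\zeta'\in E.
\end{equation}
We write $\zeta\zeta^*$ for the operator $\zeta'\mapsto\zeta\langle\zeta,\zeta'\rangle$, and we put $\mathcal R=\pi(A)'\cap L_\infty$.

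Call a sequence $(\zeta_j)$ in $E$ \emph{admissible} if $\langle\zeta_j,\zeta_j\rangle=1$ and $\|\pi(b)\zeta_j-\zeta_jb\|\to0$ for $b\in B_0$. Expanding the inner product shows that $(\xi_n)$ is admissible. An admissible sequence defines a projection $P=(\zeta_j\zeta_j^*)_j\in L_\infty$ which commutes with $\pi(B_0)$. Since $\|[P,y]\|\le\|y\|$ for all $y$, we have $\|[P,\pi(a)]\|\le\delta\|a\|$ for $a\in A$. So Lemma \ref{lem:distance} gives
\begin{equation}\label{eq:near}
\|x-P\|\le\delta\quad\text{for some self-adjoint }x\in\mathcal R .
\end{equation}

\smallskip
\noindent\emph{Step 1: an approximately multiplicative sequence.}
Let $p_n=\xi_n\xi_n^*$ and $p=(p_n)\in L_\infty$. Fix $x$ as in \eqref{eq:near} for $P=p$, and put $q=\chi(x)\in\mathcal R$. By Lemma \ref{lem:angle}, $\|q-p\|\le2\delta$ and $\|q-p\|<1/\sqrt2$. Represent $q$ by projections $q_n\in L$ with $\|q_n-p_n\|<1$ for all $n$. Then $\langle\xi_n,q_n\xi_n\rangle\ge1-\|q_n-p_n\|^2$, so we may define
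\[
\eta_n=q_n\xi_n\langle\xi_n,q_n\xi_n\rangle^{-1/2}.
\]
We have $\langle\eta_n,\eta_n\rangle=1$. The projection $r=q_n-\eta_n\eta_n^*$ satisfies $r=r(q_n-p_n)$, so $r=0$ and $q_n=\eta_n\eta_n^*$. Also $\langle\xi_n,\eta_n\rangle=\langle\xi_n,q_n\xi_n\rangle^{1/2}\ge1-\|q_n-p_n\|^2$, whence $\|\eta_n-\xi_n\|\le\sqrt2\|q_n-p_n\|$.

By \eqref{eq:inB}, the formula $\theta_n(a)=\langle\eta_n,\pi(a)\eta_n\rangle$ defines cpc maps $\theta_n\colon A\to B$. As $q$ commutes with $\pi(A)$, we have $\|\theta_n(aa')-\theta_n(a)\theta_n(a')\|\to0$ for $a,a'\in A$. Using \eqref{eq:phi}, we also have
\begin{equation}\label{eq:theta}
\begin{aligned}
\limsup_n\|\theta_n(a)\|&=\|q\pi(a)\|,\\
\limsup_n\|\theta_n(a)-a\|&\le(2+4\sqrt2)\delta\|a\|.
\end{aligned}
\end{equation}

\smallskip
\noindent\emph{Step 2: the $*$-homomorphism $a\mapsto q\pi(a)$ is injective.}
Suppose that its kernel is nonzero, and let $z\in A^{**}\subseteq C^{**}$ be the support projection of this kernel. Extend $\pi$ to a normal map $C^{**}\to(L_\infty)^{**}$, so that $q\pi(z)=0$. Approximate each term of a positive contractive approximate unit of the kernel to within $\delta$ by a self-adjoint element of $B_0$. A weak$^*$ cluster point of these elements is a self-adjoint $b\in B_0^{**}$ with $\|b-z\|\le\delta$. By Lemma \ref{lem:angle}, the projection $f=\chi(b)\in B_0^{**}$ satisfies $\|f-z\|<1/\sqrt2$, and in particular $f\neq0$.

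The $*$-homomorphism $y\mapsto p\pi(y)$ is isometric on $B_0$, since $\|p\pi(y)\|=\lim_n\|\phi_n(y)\|$. It is therefore isometric on $B_0^{**}$, so $p\pi(f)$ is a nonzero projection. Represent $(L_\infty)^{**}$ faithfully on a Hilbert space and take a unit vector $\zeta$ in the range of $p\pi(f)$. Then
\[
\|(1-q)\zeta\|=\|(p-q)\zeta\|<1/\sqrt2,\qquad\|(1-\pi(z))\zeta\|=\|\pi(f-z)\zeta\|<1/\sqrt2 .
\]
Thus $\|q\zeta\|^2+\|\pi(z)\zeta\|^2>1$, contradicting $q\pi(z)=0$.

\smallskip
\noindent\emph{Step 3: the maps $\theta_n$ are Cauchy up to unitary equivalence.}
We claim that for every finite $Y\subseteq A$ and $\vp>0$ there is $N$ such that, whenever $m,n\ge N$, some unitary $u\in\widetilde B$ satisfies
\begin{equation}\label{eq:cauchy}
\|u\theta_m(a)u^*-\theta_n(a)\|<\vp,\qquad a\in Y.
\end{equation}
If not, there are $m_j,n_j\to\infty$, necessarily with $m_j\ne n_j$, for which no such unitary exists. For $0\le s\le1$, the sequence $\bigl(\sqrt{1-s}\,\xi_{m_j}+\sqrt s\,\xi_{n_j}\bigr)_j$ is admissible. The corresponding projections $P(s)\in L_\infty$ depend continuously on $s$. Choose $0=s_0<\dots<s_l=1$ with $\|P(s_i)-P(s_{i+1})\|<1/2-\delta$.

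By \eqref{eq:near}, there are self-adjoint $y_i\in\mathcal R$ with $\|y_i-P(s_i)\|\le\delta$. For $y_0$ and $y_l$ we take the elements obtained by reindexing $x$ along $(m_j)$ and $(n_j)$. Then $\chi(y_0)=(q_{m_j})_j$ and $\chi(y_l)=(q_{n_j})_j$. Every point of the line segment from $y_i$ to $y_{i+1}$ is at distance less than $1/2$ from $P(s_i)$. Applying $\chi$ along these segments gives a continuous path of projections in $\mathcal R$. Hence there is a unitary $w=(w_j)\in\mathcal R$ with $w\chi(y_0)w^*=\chi(y_l)$.

Put $c_j=\langle\eta_{n_j},w_j\eta_{m_j}\rangle\in\widetilde B$. Since $q_n=\eta_n\eta_n^*$, we have $c_j^*c_j\to1$ and $c_jc_j^*\to1$. Since $w$ commutes with $\pi(A)$, we also have $c_j\theta_{m_j}(a)c_j^*-\theta_{n_j}(a)\to0$ for $a\in A$. For large $j$, the unitary $c_j|c_j|^{-1}$ satisfies \eqref{eq:cauchy} for the pair $m_j,n_j$. This contradiction proves the claim.

\smallskip
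\noindent\emph{Step 4: passing to the limit.}
Let $X\subseteq Y_1\subseteq Y_2\subseteq\cdots$ be finite sets with dense union in $A$, and let $\vp>0$. By Step 3, there are $n_1<n_2<\cdots$, with $n_1$ as large as we like, and unitaries $u_l\in\widetilde B$ such that
\[
\|u_l\theta_{n_{l+1}}(a)u_l^*-\theta_{n_l}(a)\|<2^{-l}\vp,\qquad a\in Y_l.
\]
The maps $\operatorname{Ad}(u_1\cdots u_l)\circ\theta_{n_{l+1}}$ converge pointwise to a map $\theta\colon A\to B$, which is a $*$-homomorphism by Step 1. Step 3 also shows that $\|\theta_n(a)\|$ converges. So $\|\theta(a)\|=\|q\pi(a)\|=\|a\|$, by \eqref{eq:theta} and Step 2. Finally, $\|\theta(a)-\theta_{n_1}(a)\|\le\vp$ for $a\in X$. The estimate in the theorem follows from \eqref{eq:theta} when $\vp$ is small and $n_1$ is large.
\end{proof}

\begin{cor}\label{cor:embed}
Let $B$ be a type $\mathrm I$ C$^*$-algebra and let $A\subseteq_\gamma B$ with $\gamma<1/2$. If $A$ or $B$ is separable, then $A$ embeds into $B$.
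\end{cor}

\begin{proof}
By Lemma \ref{lem:sep}, $A$ is separable. By Theorem \ref{thm:typeI} it is type I, and hence nuclear. Now apply Theorem \ref{thm:embed}.
\end{proof}

Subalgebras of liminary algebras are liminary, so this also replaces the constant $1/201$ in \cite[Theorem 3.3]{CSSW} by $1/2$.

\section{C$^*$-algebras which are not type $\mathrm{I}$}\label{sec:converse}

We now prove the converse of Corollary \ref{cor:embed}. The plan is to perturb the Busby map of an extension of a reduced free group algebra so that the resulting algebra is no longer exact.

Let $G$ be the free group on $g_1,g_2,\dots$, with left regular representation $\lambda$. Let $P_i$ and $Q_i$ project onto the spans of the reduced words beginning with $g_i$ and $g_i^{-1}$ respectively. Then $\lambda(g_i)=P_i\lambda(g_i)+\lambda(g_i)Q_i$, and orthogonality of these projections gives the familiar estimate
\begin{equation}\label{eq:free}
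\Big\|\sum_{i=1}^da_i\otimes\lambda(g_i)\Big\|\le2\sqrt d\,\max_i\|a_i\|
\end{equation}
for arbitrary operators $a_i$. The group $G$ is exact, so its uniform Roe algebra is nuclear \cite[Section 5.1]{BO}. Each separable subset of a nuclear algebra lies in a separable nuclear subalgebra. We may therefore fix a separable nuclear C$^*$-algebra $N\subseteq\BB(\ell^2G)$ containing $C^*_r(G)$ and $\KK=\KK(\ell^2G)$.

By the theorem of Haagerup and Thorbj{\o}rnsen \cite[Theorem 8.2]{HT}, there are unitary representations $v_n\colon G\to M_{k_n}$ with $\|v_n(x)\|\to\|\lambda(x)\|$ for all $x\in\CC G$. These define an embedding of $C^*_r(G)$ into $\prod M_{k_n}/\bigoplus M_{k_n}$. Thus, by the definition of exactness,
\begin{equation}\label{eq:HT}
\limsup_n\Big\|\sum_ga_g\otimes v_n(g)\Big\|=\Big\|\sum_ga_g\otimes\lambda(g)\Big\|
\end{equation}
for each finitely supported family $(a_g)$ in an exact C$^*$-algebra. The same holds for the conjugate representations $\bar v_n$, and along subsequences.

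For a $d$-tuple $a=(a_1,\dots,a_d)$ in a C$^*$-algebra, define
\[
\nu_m(a)=\Big\|\sum_{i=1}^da_i\otimes\bar v_m(g_i)\Big\| .
\]
This quantity is preserved by embeddings and is not increased by complete contractions. It satisfies $|\nu_m(a)-\nu_m(a')|\le\sum_i\|a_i-a_i'\|$. By \eqref{eq:free} and \eqref{eq:HT},
\begin{equation}\label{eq:test}
\limsup_m\nu_m(a)\le2\sqrt d\,\max_i\|a_i\|\quad\text{if the $a_i$ lie in an exact algebra.}
\end{equation}
Testing against conjugate representations in this way goes back to Wassermann \cite{Wa}, and is also used in \cite{JP} and \cite{HT}.

The following deformation is due to Pytlik and Szwarc \cite{PS}. Its uniform continuity at $\lambda$ is used in \cite{BOT} and \cite{OA2}. We include a short proof.

\begin{lem}\label{lem:PS}
There are unitary representations $\pi_t$ of $G$ on $\ell^2G$, for $0\le t\le1/2$, such that $t\mapsto\pi_t(g)-\lambda(g)$ is a continuous map into $\KK$ for each $g$, and
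\[
\sup_{g\in G}\|\pi_t(g)-\lambda(g)\|\le4t,\qquad\langle\pi_t(g_i)\delta_e,\delta_e\rangle=t\quad(i\ge1).
\]
\end{lem}

\begin{proof}
Put $c=\sqrt{1-t^2}$. For adjacent vertices $x,y$ of the Cayley tree, let $V(x,y)$ be the unitary which acts by
\[
\delta_x\mapsto c\delta_x-t\delta_y,\qquad\delta_y\mapsto t\delta_x+c\delta_y
\]
and fixes the other basis vectors. Then $V(y,x)=V(x,y)^*$ and $\lambda(g)V(x,y)\lambda(g)^*=V(gx,gy)$. Define $\pi_t$ on the generators by $\pi_t(g_i)=V(e,g_i)\lambda(g_i)$. This has the required coefficient. If $e=x_0,\dots,x_l=g$ is the geodesic from $e$ to $g$, then
\[
\pi_t(g)=W\lambda(g),\qquad W=V(x_0,x_1)\cdots V(x_{l-1},x_l).
\]
The operator $W$ is continuous in $t$ and fixes all basis vectors off the geodesic. Put $\zeta_0=\delta_{x_0}$ and $\zeta_j=t\zeta_{j-1}+c\delta_{x_j}$. Then $W\delta_{x_j}=c\zeta_j-t\delta_{x_{j+1}}$ for $j<l$, and $W\delta_{x_l}=\zeta_l$. So on the geodesic, the entries of $W-1$ have modulus at most $t^2$ on the diagonal, $t$ on the first subdiagonal and $t^k$ on the $k$th superdiagonal, and all other entries vanish. Hence $\|W-1\|\le t^2+t+t/(1-t)\le4t$.
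\end{proof}

Let $U_n$ be the unitary $\delta_h\otimes\xi\mapsto\delta_h\otimes v_n(h)\xi$ on $\ell^2G\otimes\CC^{k_n}$, and define
\[
\sigma_{t,n}(g)=U_n^*(\pi_t(g)\otimes v_n(g))U_n,\qquad\Delta_{t,n}(g)=\sigma_{t,n}(g)-\sigma_{0,n}(g).
\]
Then $\sigma_{0,n}(g)=\lambda(g)\otimes1$ and $\Delta_{t,n}(g)\in\KK\otimes M_{k_n}$. Twists of this form are used by Roydor \cite[Lemma 3.1]{Ro} in a problem on Ulam stability. We extend maps on $G$ linearly to $\CC G$, and entrywise to $M_r(\CC G)$.

\begin{lem}\label{lem:twist}
Let $0<t\le1/2$.
\begin{itemize}
\item[\rm(i)] For $r\ge1$ and $x\in M_r(\CC G)$,
\[
\limsup_n\sup_{0\le s\le t}\|\Delta_{s,n}(x)\|\le8t\|\lambda(x)\|.
\]
\item[\rm(ii)] For all $m$ and $d$, $\nu_m(\sigma_{t,m}(g_1),\dots,\sigma_{t,m}(g_d))\ge td$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Write $x=\sum_gx_g\otimes g$. Apply \eqref{eq:HT} with coefficients in the nuclear algebra $C([0,t],M_r\otimes\KK)$. The left hand side of (i) then equals
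\begin{equation}\label{eq:fell}
\sup_{0\le s\le t}\Big\|\sum_gx_g\otimes(\pi_s(g)-\pi_0(g))\otimes\lambda(g)\Big\| .
\end{equation}
The Fell unitaries $W_s\colon\xi\otimes\delta_h\mapsto\pi_s(h)\xi\otimes\delta_h$ satisfy $\pi_s(g)\otimes\lambda(g)=W_s(1\otimes\lambda(g))W_s^*$. By Lemma \ref{lem:PS}, $\|W_s-W_0\|\le4s$. So \eqref{eq:fell} is at most $8t\|\lambda(x)\|$.

\noindent(ii) The quantity in question is $\|\sum_i\pi_t(g_i)\otimes v_m(g_i)\otimes\bar v_m(g_i)\|$. The representation $v_m\otimes\bar v_m$ has an invariant unit vector $\Omega$, and the vector state of $\delta_e\otimes\Omega$ takes the value $td$ on this operator.
\end{proof}

\begin{lem}\label{lem:busby}
Let $I$ be an ideal in a C$^*$-algebra $\mathcal M$, let $0<\gamma<1$, and let $\beta,\beta'\colon\CC G\to\mathcal M/I$ be $*$-homomorphisms. Suppose that $\beta$ extends to an embedding of $C_r^*(G)$, and that
\[
\|\beta(x)-\beta'(x)\|\le\gamma\|\lambda(x)\|,\qquad x\in M_r(\CC G),\quad r\ge1.
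\]
Then $\beta'$ also extends to an embedding of $C^*_r(G)$. The preimages $A,A'\subseteq\mathcal M$ of the ranges of these embeddings satisfy $A\subseteq_{\cb,\gamma}A'$ and $A'\subseteq_{\cb,\gamma}A$.
\end{lem}

\begin{proof}
The norm $\|\beta'(x)\|$ lies between $(1-\gamma)\|\lambda(x)\|$ and $(1+\gamma)\|\lambda(x)\|$, which gives the first assertion. Let $a\in M_r(A)$ have image $\beta(x)$, where $x\in M_r(C_r^*(G))$. Then $\|x\|\le\|a\|$. Lift $\beta(x)-\beta'(x)$ to an element $y\in M_r(\mathcal M)$ of the same norm. Then $a-y\in M_r(A')$ and $\|y\|\le\gamma\|a\|$. The other near inclusion follows by symmetry.
\end{proof}

Taking $I$ to be the compact operators gives the close nonisomorphic algebras promised in the introduction.

\begin{thm}\label{thm:close}
There are separable unital C$^*$-algebras $A_t$, $0\le t<1/8$, on a separable Hilbert space $\Hs$, with the following properties.
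\begin{itemize}
\item[\rm(i)] For $t>0$, $A_t\subseteq_{\cb,8t}A_0$ and $A_0\subseteq_{\cb,8t}A_t$.
\item[\rm(ii)] $A_0$ is contained in a separable nuclear C$^*$-algebra on $\Hs$, and so is exact.
\item[\rm(iii)] For $t>0$, $A_t$ is not exact. In particular, it is not isomorphic to $A_0$ and does not embed into any nuclear C$^*$-algebra.
\end{itemize}
\end{thm}

\begin{proof}
Let $\Hs=\bigoplus_n\ell^2G\otimes\CC^{k_n}$ and $\sigma_t=\bigoplus_n\sigma_{t,n}$, and put
\[
A_t=C^*(\sigma_t(G))+\KK(\Hs).
\]
Since $\sigma_0$ is an infinite multiple of $\lambda$, it induces an embedding of $C_r^*(G)$ into the Calkin algebra. Each $\Delta_{t,n}(x)$ is compact, so $\sigma_t(x)-\sigma_0(x)$ has essential norm $\limsup_n\|\Delta_{t,n}(x)\|$. Thus (i) follows from Lemmas \ref{lem:twist} (i) and \ref{lem:busby}.

For (ii), $A_0$ lies in $N\otimes1+\KK(\Hs)$, which is an extension of nuclear algebras. For (iii), choose $d>4/t^2$ and let $a$ be the tuple of unitaries $\sigma_t(g_1),\dots,\sigma_t(g_d)$. Lemma \ref{lem:twist} (ii) gives $\nu_m(a)\ge td>2\sqrt d$ for all $m$. By \eqref{eq:test}, $A_t$ is not exact.
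\end{proof}

To carry out this construction beside an arbitrary algebra which is not type I, we have to lift it from a subquotient. We use the Choi--Effros theorem \cite{CE}, that a cpc map from a separable nuclear C$^*$-algebra into a quotient has a cpc lifting. The next lemma is a standard application of quasicentral approximate units.

\begin{lem}\label{lem:lift}
Let $\rho\colon D\to E$ be a surjective $*$-homomorphism of separable C$^*$-algebras, with $E$ nuclear. There are cpc maps $\psi_j\colon C_0((0,1],E)\to D$ such that, for all $f,f'\in C_0((0,1],E)$ and $b\in D$, the following tend to zero in norm as $j\to\infty$:
\begin{align*}
&\psi_j(ff')-\psi_j(f)\psi_j(f'),&&\rho(\psi_j(f))-f(1),\\
&b\psi_j(f)-\psi_j(\rho(b)f),&&\psi_j(f)b-\psi_j(f\rho(b)).
\end{align*}
\end{lem}

\begin{proof}
Let $(e_j)$ be an approximate unit for $\ker\rho$ which is quasicentral in $D$. The positive contraction $h=(1-e_j)_j\in(\widetilde D)_\infty$ commutes with $D$ and annihilates $\ker\rho$. So $\varphi\otimes\rho(b)\mapsto\varphi(h)b$ defines a $*$-homomorphism $C_0(0,1]\otimes E\to D_\infty$. Let $(\psi_j)$ be a cpc lifting of it to $\ell^\infty(D)$. The four properties are immediate for elementary tensors, and follow in general by linearity and continuity.
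\end{proof}

We can now prove the converse to the embedding theorem. The counting argument at the end of the proof is that of Junge and Pisier \cite{JP}.

\begin{thm}\label{thm:converse}
Let $B\subseteq\BB(\Hs)$ be a C$^*$-algebra which is not type $\mathrm I$, let $Z$ be a separable C$^*$-algebra, and let $0<\gamma<1$. Then there are separable C$^*$-algebras $B_0\subseteq B$ and $A\subseteq\BB(\Hs)$ such that
\[
A\subseteq_{\cb,\gamma}B_0,\qquad B_0\subseteq_{\cb,\gamma}A,
\]
and $A$ is neither exact nor embeddable into $Z$.
\end{thm}

\begin{proof}
Put $t=\gamma/8$ and fix $d$ with $td\ge5\sqrt d+2$. Define $f_{n,g}\in C_0((0,1],\KK\otimes M_{k_n})$ by $f_{n,g}(s)=\Delta_{st,n}(g)$. Then $\|f_{n,g}\|\le4t\le1$ and $f_{n,g}^*=f_{n,g^{-1}}$. Since the $\sigma_{st,n}$ are representations,
\begin{equation}\label{eq:cocycle}
f_{n,gh}=f_{n,g}f_{n,h}+(\lambda(g)\otimes1)f_{n,h}+f_{n,g}(\lambda(h)\otimes1).
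\end{equation}
Let $F_n$ be the tuple $(f_{n,g_1},\dots,f_{n,g_d})$. For fixed $n$, \eqref{eq:test} gives $\limsup_m\nu_m(F_n)\le2\sqrt d$. For fixed $m$, apply Lemma \ref{lem:twist} (i) and \eqref{eq:free} to $x=\sum_{i\le d}\bar v_m(g_i)\otimes g_i$. This gives $\limsup_n\nu_m(F_n)\le2\sqrt d$. After passing to a subsequence of $(v_n)$, we may therefore assume that
\begin{equation}\label{eq:offdiag}
\nu_m(F_n)\le3\sqrt d,\qquad m\ne n.
\end{equation}

\smallskip
\noindent\emph{Step 1: a subquotient of $B$.}
Let $J_n=N\otimes M_{k_n}$, with unit $z_n$, and let $J$ be the $c_0$-direct sum of the $J_n$. Embed $N$ into $\prod_nJ_n$ by $y\mapsto(y\otimes1)_n$, and put $E=N+J$. This algebra is separable and nuclear, and $E/J\cong N$. By Kirchberg's theorem \cite{Ki}, every separable exact C$^*$-algebra is a quotient of a subalgebra of $M_{2^\infty}$. Combining this with the theorem of Glimm and Sakai, we find a separable C$^*$-subalgebra $D\subseteq B$ and a surjective $*$-homomorphism $\rho\colon D\to E$.

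Put $I=\rho^{-1}(J)$. Let $\Lambda\colon N\to D$ be a cpc lifting of the inclusion $N\subseteq E$, and put $b_g=\Lambda(\lambda(g))$. Modulo $I$, the map $\Lambda$ is a $*$-isomorphism of $N$ onto $D/I$. The C$^*$-algebra
\[
\mathcal M=\{y\in\BB(\Hs):yI+Iy\subseteq I\}
\]
contains $D$, and has $I$ as an ideal.

Take a positive lift of $\sum_n2^{-n}z_n$ and add a strictly positive element of $\ker\rho$. The result is a strictly positive element $a$ of $I$ with $\rho(a)=\sum_n2^{-n}z_n$. Let $\varphi_n\colon[0,\infty)\to[0,1]$ be continuous and supported in $(\frac34\,2^{-n},\frac32\,2^{-n})$, with $\varphi_n(2^{-n})=1$. The elements $a_n=\varphi_n(a)\in I$ are mutually orthogonal positive contractions, with $\rho(a_n)=z_n$ and $\|aa_n\|\le2^{1-n}$.

For a bounded sequence $(y_n)$ in $D$, the sum $y=\sum_na_ny_na_n$ converges strongly, and $\|y\|=\sup_n\|a_ny_na_n\|$. The series for $ay$ and $ya$ converge in norm in $I$. Since $aI$ and $Ia$ are dense in $I$, it follows that $y\in\mathcal M$. Removing finitely many terms shows that
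\begin{equation}\label{eq:tail}
\|y+I\|\le\limsup_n\|y_n\|.
\end{equation}
These statements also hold for matrices over $D$.

\smallskip
\noindent\emph{Step 2: the perturbed algebras.}
Take $\psi_j$ from Lemma \ref{lem:lift}, and define
\[
w_n(g)=a_n\psi_{j(n)}(f_{n,g})a_n\in I,
\]
where $j(n)$ is chosen as follows. For fixed $n$ and $g$, we have $z_nf_{n,g}z_n=f_{n,g}$, so $a_n\psi_j(f_{n,g})a_n-\psi_j(f_{n,g})\to0$ as $j\to\infty$. By \eqref{eq:cocycle} and Lemma \ref{lem:lift}, we can take $j(n)$ so large that
\begin{equation}\label{eq:error}
\|w_n(gh)-w_n(g)w_n(h)-b_gw_n(h)-w_n(g)b_h\|\le2^{-n}
\end{equation}
for all $g,h$ among the first $n$ elements in a fixed enumeration of $G$, and also
\begin{equation}\label{eq:top}
\|\rho(w_n(g_i))-\Delta_{t,n}(g_i)\|\le1/d,\qquad1\le i\le d.
\end{equation}
For $S\subseteq\NN$, put
\[
u_S(g)=b_g+\sum_{n\in S}w_n(g)\in\mathcal M .
\]
Then $\|u_S(g)\|\le2$ and $u_S(g)^*=u_S(g^{-1})$. We have $w_m(g)w_n(h)=0$ for $m\ne n$. Hence $u_S(gh)-u_S(g)u_S(h)$ is the sum of $b_{gh}-b_gb_h\in I$ and a series in $I$ which converges in norm by \eqref{eq:error}. So $g\mapsto u_S(g)+I$ defines a $*$-homomorphism $\beta_S\colon\CC G\to\mathcal M/I$.

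The map $\beta_\emptyset$ extends to an embedding of $C^*_r(G)$ into $D/I$. By \eqref{eq:tail} and Lemma \ref{lem:twist} (i),
\[
\|\beta_S(x)-\beta_\emptyset(x)\|\le\gamma\|\lambda(x)\|,\qquad x\in M_r(\CC G).
\]
Let $A_S$ be the separable C$^*$-algebra generated by $I$ and $u_S(G)$, and put $B_0=A_\emptyset\subseteq D$. Lemma \ref{lem:busby} gives $A_S\subseteq_{\cb,\gamma}B_0$ and $B_0\subseteq_{\cb,\gamma}A_S$.

\smallskip
\noindent\emph{Step 3: recovering $S$.}
Let $\mathbf u_S=(u_S(g_1),\dots,u_S(g_d))$. Suppose that $m\notin S$. The map $\Lambda$ and the maps $a_n\psi_{j(n)}(\cdot)a_n$ are complete contractions, and the latter have orthogonal ranges. So \eqref{eq:free} and \eqref{eq:offdiag} give
\begin{equation}\label{eq:out}
\nu_m(\mathbf u_S)\le2\sqrt d+3\sqrt d=5\sqrt d,\qquad m\notin S.
\end{equation}
Now suppose that $m\in S$. The surjection $y\mapsto z_m\rho(y)$ of $I$ onto the unital algebra $J_m$ extends to a $*$-homomorphism on $\mathcal M$, given by $y\mapsto z_m\rho(ya_m)$. It sends $u_S(g_i)$ to $\lambda(g_i)\otimes1+\rho(w_m(g_i))$, which is within $1/d$ of $\sigma_{t,m}(g_i)$ by \eqref{eq:top}. Lemma \ref{lem:twist} (ii) now gives
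\begin{equation}\label{eq:in}
\nu_m(\mathbf u_S)\ge td-1\ge5\sqrt d+1,\qquad m\in S.
\end{equation}

If $A_S$ is exact, then $\limsup_m\nu_m(\mathbf u_S)\le4\sqrt d$ by \eqref{eq:test}, so $S$ is finite by \eqref{eq:in}. Next, suppose that $S\ne S'$ and that $\theta\colon A_S\to Z$ and $\theta'\colon A_{S'}\to Z$ are embeddings. Take $m$ in exactly one of the two sets. Then \eqref{eq:out} and \eqref{eq:in} show that
\[
\sum_{i=1}^d\|\theta(u_S(g_i))-\theta'(u_{S'}(g_i))\|\ge1 .
\]
As $Z^d$ is separable, $A_S$ embeds into $Z$ for only countably many $S$. We take $A=A_S$ for any infinite set $S$ outside this countable family.
\end{proof}

Combining the last three sections gives the characterisation in the title.

\begin{cor}\label{cor:char}
For a separable C$^*$-algebra $B\subseteq\BB(\Hs)$, the following are equivalent, where $A$ ranges over the C$^*$-subalgebras of $\BB(\Hs)$.
\begin{itemize}
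\item[\rm(i)] $B$ is type $\mathrm I$.
\item[\rm(ii)] Whenever $A\subseteq_\gamma B$ with $\gamma<1/2$, $A$ embeds into $B$.
\item[\rm(iii)] For some $\gamma>0$, every $A\subseteq_{\cb,\gamma}B$ embeds into $B$.
\item[\rm(iv)] For some $\gamma>0$, every $A\subseteq_{\cb,\gamma}B$ is exact.
\end{itemize}
\end{cor}

\begin{proof}
Corollary \ref{cor:embed} shows that (i) implies (ii), which clearly implies (iii). Theorem \ref{thm:typeI} shows that (i) implies (iv). If (i) fails, then Theorem \ref{thm:converse} with $Z=B$ shows that both (iii) and (iv) fail.
\end{proof}

We end with two remarks. First, the failure of the embedding theorem for nuclear $B$ is unrelated to the similarity problem. Let $B\supseteq A_0$ be the nuclear algebra in Theorem \ref{thm:close}. Then $A_t\otimes\KK\subseteq_\gamma B\otimes\KK$ for every $\gamma>8t$. For $t>0$ the smaller algebra is not exact, although it has property $D_{3/2}$ by \cite[Lemma 2.5]{CSSW}. Second, the embeddings of Theorem \ref{thm:embed} are close to the inclusion only on finite sets. Johnson's examples \cite{Jo} show that uniform closeness cannot be required, even for liminary algebras.

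\end{document}
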